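\documentclass[12pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\bQ}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\gp}{\mathfrak{p}}
\newcommand{\hh}{\hat{h}}
\newcommand{\et}{\quad\mbox{and}\quad}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Rel}{Rel}
\DeclareMathOperator{\GL}{GL}

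\begin{document}

\title[Mahler functions of several variables]
{An optimal independence measure for values of Mahler functions of several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11J82; Secondary 11J85, 11B37, 11B85}

\begin{abstract}
A Mahler function of several variables is a coordinate of a solution of a linear system
$F(z)=A(z)F(\Omega z)$, where $\Omega$ is a monomial transformation. We consider the
transformations introduced by Mahler in 1929, whose matrix has an irreducible characteristic
polynomial with a dominant root. We show that the values of any finite family of such functions
at an algebraic point admit a measure with exponent $O(d^t)$ in degree $d$, where $t$ is the
transcendence degree of these values. By the box principle, this order of growth is best
possible. In particular, each transcendental value is an $S$-number, and so is each real number
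whose digits are produced by a primitive substitution with irreducible characteristic
polynomial, unless these digits are all equal. The proof uses no multiplicity estimate. It rests
on an analog of the Skolem--Mahler--Lech theorem for linear recurrences whose coefficients are
evaluated along an orbit of $\Omega$.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Mahler's method was introduced in \cite{Ma} for functions of several variables, but its
quantitative side has been worked out mostly in one variable. The goal of this paper is to
establish, for linear systems in Mahler's original setting, a measure of algebraic independence
whose exponent has the optimal order of growth, and thereby to locate the values of these
functions in Mahler's classification.

Let $\Omega=(\omega_{i,j})$ be an $n\times n$ matrix with non-negative integer entries. For
$z=(z_1,\dots,z_n)$, we denote by $\Omega z$ the point whose $i$-th coordinate is
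$z_1^{\omega_{i,1}}\cdots z_n^{\omega_{i,n}}$. As in \cite{Ma}, we assume throughout that
\begin{itemize}
\item[(M)] \emph{the characteristic polynomial of $\Omega$ is irreducible over $\bQ$ and has a
real root $\rho>1$ which exceeds the absolute values of its other roots.}
\end{itemize}
By an \emph{$\Omega$-Mahler function}, we mean a coordinate of a column vector $F$ of power
series in $z$, convergent near the origin and with coefficients in a number field, such that
\[
 F(z)=A(z)F(\Omega z)
\]
for some square matrix $A$ with entries in $\Qbar(z)$. Writing $\|P\|$ for the maximum of the
absolute values of the coefficients of a polynomial $P$, we prove the following.

\begin{theorem}
\label{thm:main}
Let $\alpha\in(\Qbar^{\,*})^n$ be a point such that $\Omega^k\alpha$ tends to the origin as
$k\to\infty$, and let $f_1,\dots,f_m$ be $\Omega$-Mahler functions which converge on an open
polydisk centered at the origin and containing $\alpha$. Put $\xi_i=f_i(\alpha)$, and denote by
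$t$ the transcendence degree of $\bQ(\xi_1,\dots,\xi_m)$ over $\bQ$. Then there exist a constant
$C>0$ and, for each integer $d\ge 1$, a constant $c(d)>0$ such that
\[
 |P(\xi_1,\dots,\xi_m)|\ge c(d)\,\|P\|^{-Cd^{\,t}}
\]
for every $P\in\bZ[X_1,\dots,X_m]$ of degree $\le d$ with $P(\xi_1,\dots,\xi_m)\neq 0$.
\end{theorem}

The functions $f_i$ need not be algebraically independent, they need not form a solution of a
system by themselves, and the orbit of $\alpha$ may meet the singularities of their systems.
The factor $d^t$ cannot be improved. Indeed, when $M=\binom{d+t}{t}>2$, the box principle yields
infinitely many integer polynomials $P$ of degree $\le d$ with
$0<|P(\xi_1,\dots,\xi_m)|\ll\|P\|^{1-M/2}$.

For $\xi\in\bC$, let $w_d(\xi)$ be the supremum of the real numbers $w$ such that
$0<|P(\xi)|\le\|P\|^{-w}$ for infinitely many $P\in\bZ[X]$ of degree $\le d$. A transcendental
number $\xi$ is an \emph{$S$-number} if $w_d(\xi)=O(d)$, a \emph{$U$-number} if some $w_d(\xi)$
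is infinite, and a \emph{$T$-number} otherwise (see \cite[Chapter 3]{Bu}). The case $m=1$ of the
theorem thus gives:

\begin{corollary}
\label{cor:S}
Each of the numbers $f_i(\alpha)$ in Theorem \ref{thm:main} is either algebraic or an $S$-number.
\end{corollary}

An important source of such numbers is provided by substitutions. Let $\varphi$ be a substitution
on the letters $1,\dots,n$, and let $\omega_{i,j}$ be the number of occurrences of $j$ in
$\varphi(i)$. For $n\ge2$, condition (M) means that $\varphi$ is primitive with irreducible
characteristic polynomial.

\begin{corollary}
\label{cor:subst}
Suppose that the matrix of $\varphi$ satisfies \textup{(M)}, and let $a_0a_1a_2\cdots$ be an
infinite word fixed by $\varphi$. For any map $\epsilon\colon\{1,\dots,n\}\to\Qbar$ and any
$\beta\in\Qbar$ with $|\beta|>1$, the number
\[
 \xi=\sum_{k\ge0}\epsilon(a_k)\beta^{-k}
\]
is either algebraic or an $S$-number. If $\beta\ge 2$ is an integer and $\epsilon$ is a
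non-constant map to $\{0,1,\dots,\beta-1\}$, then $\xi$ is an $S$-number.
\end{corollary}

To see this, denote by $[W]\in\bZ^n$ the vector which counts the occurrences of each letter in a
word $W$, and put $F_j(z)=\sum_{a_k=j}z^{[a_0\cdots a_{k-1}]}$. These series converge in the open
unit polydisk and satisfy
\[
 F_j(z)=\sum_{i=1}^n\Big(\sum_{W}z^{[W]}\Big)F_i(\Omega z),
\]
where $W$ runs through the words for which $Wj$ is a prefix of $\varphi(i)$. As $\xi$ is the value
of $\sum_j\epsilon(j)F_j$ at $(1/\beta,\dots,1/\beta)$, the first assertion follows from Corollary
\ref{cor:S}. For the second one, note that the frequencies of the letters form a left eigenvector
of $\Omega$ and so, by (M), are linearly independent over $\bQ$. Hence some digit of $\xi$ has an
irrational frequency, and $\xi\notin\bQ$. Since a fixed point of a primitive substitution has at
most linear block complexity, $\xi$ is transcendental by the theorem of Adamczewski and Bugeaud
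\cite{AB1}. For example, the Tribonacci substitution $1\mapsto12$, $2\mapsto13$, $3\mapsto1$ yields
the $S$-number $0.1213121121312\ldots$

Let us compare these statements with earlier work. In one variable, measures of the above shape
go back to Nesterenko \cite{Ne1}, Becker \cite{Be} and Nishioka \cite{Ni}, for the values at a
regular point of a full solution of a system, with algebraically independent coordinates.
Adamczewski and Faverjon \cite{AF2,AF3} recently obtained Liouville type inequalities for arbitrary
Mahler functions of one variable. These exclude $U$-numbers, but their exponent of $d$ is governed
by the transcendence degree of a field of functions rather than by that of the given numbers. For
the expansions in an integer base of Corollary \ref{cor:subst}, the quantitative subspace theorem
gives a bound of the form $w_d(\xi)\le(2d)^{c\log(3d)\log\log(3d)}$, due to Adamczewski and Bugeaud
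\cite{AB2}, which leaves open whether $\xi$ is an $S$-number or a $T$-number. The same alternative
arises for irrational automatic numbers, which Becker conjectured to be $S$-numbers (see
\cite{AC}). His conjecture is contained in the case $n=1$ of Corollary \ref{cor:S}.

Our main concern is the case $n\ge 2$, where there is a further obstacle. An auxiliary polynomial
of degree $D$ in one function and of total degree $N$ in $z$ can be made to vanish only to an order
of about $ND^{1/n}$, and this leads at best to $w_d\ll d^n$. We avoid this loss by observing that,
at every place, the size of a monomial along the orbit of $\alpha$ is governed by a single linear
form in its exponent. We may then use Laurent polynomials supported on arbitrarily wide slabs, and
count their coefficients as if there were only one variable. The role of the multiplicity estimate
is taken by the following result, which has its own interest.

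\begin{theorem}
\label{thm:rec}
Let $\alpha$ be as in Theorem \ref{thm:main}, let $a_0,\dots,a_r\in\Qbar[z]$ with $a_r\neq0$, and
let $u$ be a sequence of algebraic numbers satisfying
\[
 a_r(\Omega^k\alpha)u(k+r)+\cdots+a_0(\Omega^k\alpha)u(k)=0 \quad (k\ge0).
\]
Then there is an integer $q\ge1$ such that, in each residue class modulo $q$, either $u(k)=0$ for
all large $k$, or $\rho^{-k}\log|u(k)|$ tends to a finite limit.
\end{theorem}

In particular, the set of zeros of $u$ is ultimately periodic. This is a statement of dynamical
Mordell--Lang type for a skew-linear map, in the spirit of the problems studied by Wibmer
\cite{Wi} and by Ghioca and Xie \cite{GX}.

The paper is organized as follows. Section \ref{sec:zeros} deals with the zeros of $u$. The product
formula shows that the linear relations which hold along an infinite set of indices are spanned by
relations of bounded size. Since $\Omega$ expands sizes, this reduces the problem to recurrences
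with constant coefficients. In Section \ref{sec:growth}, we deduce the existence of the limits,
with one modulus $q$ for all elements of a finitely generated algebra of such sequences. There we
use the device, familiar from the Siegel--Shidlovskii method, of replacing one small polynomial by
all of its multiples of bounded degree.

In Section \ref{sec:constr}, we construct the auxiliary polynomials. Following an idea of
Adamczewski and Faverjon \cite{AF1}, we let their coefficients depend on the entries of the
iterated matrix of the system, taken modulo the algebraic relations that these satisfy. We obtain
no upper bound for the rate at which their values decrease. However, we know that this rate exists
and is finite, along an arithmetic progression which does not depend on the degree. In Section
\ref{sec:proof}, we show that this suffices to run Nesterenko's induction on the dimension
\cite{Ne1,Ne2}.

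We finally point out two limitations. The proof gives no value for $c(d)$. Moreover, the
irreducibility in (M) is used in an essential way in Section \ref{sec:zeros}, so that the
classification of the numbers attached to arbitrary substitutions is not settled here.

\section{Preliminaries}
\label{sec:prelim}

We denote by $\bN$ the set of non-negative integers. A \emph{progression} is a set $a+q\bN$ with
$a,q\in\bN$ and $q\ge 1$. We fix $\alpha$ as in Theorem \ref{thm:main} and put
$y_k=\Omega^k\alpha$. We also fix a number field $K\subset\bC$ containing the coordinates of
$\alpha$ and the coefficients of all the series and rational functions under consideration.

Each embedding of $K$ in $\bC$ and each prime ideal of its ring of integers provides an absolute
value $|\ |_v$ on $K$. We normalize the ultrametric ones so that $\prod_v|x|_v=1$ for $x\in K^*$.
For a non-zero vector or polynomial $x$ over $K$, we put $h(x)=\sum_v\log\|x\|_v$, where
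$\|\ \|_v$ is the maximum norm. Liouville's inequality reads
\begin{equation}
\label{eq:Liouville}
 \big|\log|x|\big|\le h(1,x) \quad (x\in K^*).
\end{equation}

By (M) and the Perron--Frobenius theorem, $\rho^{-k}\Omega^k$ converges to a matrix
$(\ell_i\ell'_j)$ with positive $\ell_i$ and $\ell'_j$, and we may assume that $\ell_1=1$. For a row
vector $\gamma\in\bZ^n$, we call
\[
 \ell(\gamma)=\gamma_1\ell_1+\cdots+\gamma_n\ell_n
\]
the \emph{weight} of the monomial $z^\gamma$. We have $(\Omega z)^\gamma=z^{\gamma\Omega}$ and
$\ell(\gamma\Omega)=\rho\,\ell(\gamma)$. The kernel of $\ell$ in $\bQ^n$ is a proper subspace
stable under $\Omega$, so it is zero by (M). Thus distinct monomials have distinct weights.

Put $\kappa_v=-\sum_j\ell'_j\log|\alpha_j|_v$. Then $\sum_v\kappa_v=0$ and
\begin{equation}
\label{eq:monomial}
 \lim_{k\to\infty}\rho^{-k}\log|y_k^\gamma|_v=-\kappa_v\,\ell(\gamma).
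\end{equation}
We write $\kappa_0$ for the number $\kappa_v$ attached to the inclusion $K\subset\bC$. It is
positive, because $\sum_j\ell'_j\log|y_{k,j}|=-\kappa_0\rho^k$ and $y_k\to0$. We also set
\[
 \kappa=\sum_v\max\{0,\kappa_v\}=\sum_v\max\{0,-\kappa_v\}>0.
\]

Let $\cR=K[z_1^{\pm1},\dots,z_n^{\pm1}]$ and $\cM=K(z)$. If all monomials of $P\in\cR$ have their
weights in $[a,b]$, then \eqref{eq:monomial} gives
\begin{equation}
\label{eq:local}
 \log|P(y_k)|_v\le\big(\max\{-\kappa_va,-\kappa_vb\}+o(1)\big)\rho^k,
\end{equation}
and the term $o(1)$ can be omitted for all $v$ outside a finite set which is independent of $k$.

Let $\cO\supset\cR$ be the ring of all series $z^\gamma G$ where $\gamma\in\bZ^n$ and where
$G\in K[[z]]$ converges near the origin. For $G\in\cO$ and $T\in\bR$, the terms of $G$ of weight
$<T$ are finite in number, and we denote their sum by $G^{[T]}$. We write $\ord G$ for the least
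weight occurring in $G$, with $\ord0=\infty$. This is a valuation, which we extend to $\cM$. For
non-zero $G\in\cO$, we have
\begin{equation}
\label{eq:ord}
 \lim_{k\to\infty}\rho^{-k}\log|G(y_k)|=-\kappa_0\ord G.
\end{equation}
Indeed, the terms of total degree $\ge N$ of a convergent series contribute $O(\|y_k\|^N)$, which
is negligible if $N$ is large, and the term of least weight dominates the finitely many others.

Let $\cS$ be the ring of sequences $u=(u(k))$ of elements of $K$, defined for all large $k$, two
sequences being identified if they ultimately agree. Let $\sigma$ be the shift, given by
$(\sigma u)(k)=u(k+1)$. By \eqref{eq:ord}, the map $P\mapsto(P(y_k))$ identifies $\cM$ with a
subfield of $\cS$, on which $(\sigma P)(z)=P(\Omega z)$ and $\ord\sigma P=\rho\ord P$. We say that
$u\in\cS$ is \emph{recurrent} if it lies in a finite dimensional $\cM$-subspace of $\cS$ which is
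stable under $\sigma$. For a finite family $x$ of elements of $\cS$, we define
\[
 \hh(x)=\limsup_{k\to\infty}\rho^{-k}h(1,x(k)).
\]

\begin{lemma}
\label{lemma:height}
Let $x$ be a column of recurrent sequences. Then $\hh(x)$ is finite. If $P$ is a matrix over $\cR$
with weights in $[0,N]$, then $\hh(Px)\le\kappa N+\hh(x)$.
\end{lemma}

\begin{proof}
For the first assertion, we may enlarge $x$ so that $\sigma x=Mx$ for a matrix $M$ over $\cM$. As
the entries of $M(y_k)$ have height $O(\rho^k)$, we get $h(1,x(k+1))\le h(1,x(k))+O(\rho^k)$ and
so $h(1,x(k))=O(\rho^k)$. The second assertion follows by summing \eqref{eq:local} over all $v$.
\end{proof}

The next lemma is our substitute for the usual count of coefficients.

\begin{lemma}
\label{lemma:count}
Let $(G_{j,i})$ be an $s\times r$ matrix over $\cR$, and let $I_1,\dots,I_r,J_1,\dots,J_s$ be
intervals of the form $[a,b)$ whose lengths are integers satisfying $\sum|I_i|>\sum|J_j|$. Then
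there exist $P_1,\dots,P_r\in\cR$, not all zero, such that $P_i$ has its weights in $I_i$ for each
$i$, and $\sum_iG_{j,i}P_i$ has no weight in $J_j$ for each $j$.
\end{lemma}

\begin{proof}
Let $W\in\bN$. Since $\ell_1=1$, an interval $[a,b)$ of integer length contains the weights of
exactly $(b-a)(2W+1)^{n-1}$ monomials $z^\gamma$ with $|\gamma_2|,\dots,|\gamma_n|\le W$. We seek
each $P_i$ as a linear combination of such monomials. The monomials of $G_{j,i}P_i$ then satisfy
$|\gamma_2|,\dots,|\gamma_n|\le W+W_0$ for an integer $W_0$ which is independent of $W$. So we have
$(2W+1)^{n-1}\sum|I_i|$ unknowns and at most $(2W+2W_0+1)^{n-1}\sum|J_j|$ homogeneous linear
equations. For large $W$, there are more unknowns than equations.
\end{proof}

We end this section with the results of elimination theory that we need. Let $\xi\in\bC^t$ with
$t\ge1$. For a non-zero homogeneous polynomial $Q\in K[X_0,\dots,X_t]$, put
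\[
 \|Q\|_\xi=|Q(1,\xi)|\,\|Q\|^{-1}\,\|(1,\xi)\|^{-\deg Q}.
\]
To each unmixed homogeneous ideal $J$ of $K[X_0,\dots,X_t]$ of projective dimension $r-1\ge0$,
Nesterenko attaches, through its Chow form, a degree $\deg J$, a height $h(J)\ge0$ and an absolute
value $|J(\xi)|$ at the point $(1,\xi)$. We write $\dist(\xi,J)$ for the projective distance from
that point to the set of complex zeros of $J$. The following statements are Propositions 4.7, 4.8,
4.13 and 4.11 of \cite{Ne2}. In them, $O(1)$ is bounded in terms of $K$, $t$ and the degrees
involved.

\begin{proposition}
\label{prop:elim}
Let $J$ and $Q$ be as above, and let $\gp$ be a non-zero homogeneous prime ideal of dimension
$r-1\ge 0$.
\begin{enumerate}
\item[(i)] If $\gp_j$ and $k_j$ are the radicals and the exponents of the primary components of
$J$, then $\sum k_j\deg\gp_j=\deg J$, $\sum k_jh(\gp_j)\le h(J)+O(1)$ and
$\sum k_j\log|\gp_j(\xi)|\le\log|J(\xi)|+O(1)$.
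\item[(ii)] If $J=(Q)$, then $\deg J=\deg Q$, $h(J)\le h(Q)+O(1)$ and
$\log|J(\xi)|\le\log\|Q\|_\xi+O(1)$.
\item[(iii)] We have $r\deg(\gp)\log\dist(\xi,\gp)\le\log|\gp(\xi)|+h(\gp)+O(1)$.
\item[(iv)] Suppose that $Q\notin\gp$ and $\deg Q\ge 1$. Put $H=h(\gp)\deg Q+h(Q)\deg\gp$. Put also
$\delta=\|Q\|_\xi$ if $\dist(\xi,\gp)<\|Q\|_\xi$, and $\delta=|\gp(\xi)|$ otherwise. If $r=1$, then
$0\le\log\delta+H+O(1)$. If $r\ge2$, there is an unmixed homogeneous ideal $J'$ of dimension $r-2$
with $\deg J'\le\deg\gp\deg Q$,
\[
 h(J')\le H+O(1) \et \log|J'(\xi)|\le\log\delta+H+O(1).
\]
\end{enumerate}
\end{proposition}

\section{Zeros of recurrent sequences}
\label{sec:zeros}

In this section, we show that the set of zeros of a recurrent sequence is ultimately periodic. Given
a column $x$ of $r$ recurrent sequences and an infinite set $Z$ of integers, bounded from below, we
denote by $\Rel(Z)$ the $\cM$-vector space of all rows $p\in\cM^r$ such that $px$ vanishes at each
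large $k\in Z$.

\begin{lemma}
\label{lemma:relations}
There is an integer $N$, depending on $x$ but not on $Z$, such that $\Rel(Z)$ has a basis made of
elements of $\cR^r$ with weights in $[0,N]$.
\end{lemma}

\begin{proof}
Choose an integer $g>\hh(x)/\kappa$ and put $N=rg+1$. Let $p$ be a member of the basis of $\Rel(Z)$
in reduced echelon form. Any element of $\Rel(Z)$ which has a zero entry wherever $p$ does is
proportional to $p$. We rescale $p$ so that its entries are relatively prime elements of the
factorial ring $\cR$, and so that the least weight occurring in them is $0$. It suffices to show
that all weights of $p$ are then at most $N$.

By Lemma \ref{lemma:count}, there is a non-zero $\lambda\in\cR$ with weights in $[0,N)$ such that no
entry of $\lambda p$ has a weight in $[N,N+g)$. Write $\lambda p=p'+p''$, where $p'$ collects the
terms of weight $<N$ and $p''$ those of weight $\ge N+g$. As $\ord\lambda<N$, we have $p'\neq0$. For
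each large $k\in Z$, put
\[
 \theta_k=p'(y_k)x(k)=-p''(y_k)x(k).
\]
We apply \eqref{eq:local} to the first expression when $\kappa_v\le0$, and to the second one when
$\kappa_v>0$. This gives
\[
 \log|\theta_k|_v\le\log\|(1,x(k))\|_v
   -\big(N\kappa_v+g\max\{0,\kappa_v\}+o(1)\big)\rho^k ,
\]
without the term $o(1)$ for $v$ outside a fixed finite set. The sum of the right hand sides over all
$v$ is at most $(\hh(x)-g\kappa+o(1))\rho^k$, which is negative for large $k$. By the product
formula, we get $\theta_k=0$ for each large $k\in Z$, that is $p'\in\Rel(Z)$. Thus $p'=\lambda'p$
for some $\lambda'\in\cM$, and $\lambda'\in\cR$ since the entries of $p$ are relatively prime.
Multiplication by a non-zero element of $\cR$ does not decrease the difference between the largest
and the least weight of a vector. As this difference is less than $N$ for $p'$, the same holds
for $p$.
\end{proof}

We say that a sequence $(c_j)_{j\ge0}$ in $\cM$ is \emph{bounded} if there is a constant $C$ such
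that each $c_j$ is a quotient of two elements of $\cR$ with weights in $[0,C]$. Products of bounded
sequences are bounded, and so are their quotients when they are defined.

\begin{lemma}
\label{lemma:constant}
If $c\in\cM$ and if the sequence $(\sigma^jc)_{j\ge0}$ is bounded, then $c\in K$.
\end{lemma}

\begin{proof}
Suppose that $c\notin K$. Then $\ord(c-c_0)$ is finite and non-zero for some $c_0\in K$. Indeed, if
$\ord c\neq0$, we take $c_0=0$. Otherwise, the numerator and the denominator of $c$ have the same
monomial of least weight, because $\ell$ is injective, and we take for $c_0$ the quotient of its two
coefficients. If $\sigma^jc=P/Q$ where $P$ and $Q$ have their weights in $[0,C]$, we find
\[
 \rho^j\,|\ord(c-c_0)|=|\ord(P-c_0Q)-\ord Q|\le C,
\]
which is impossible for large $j$.
\end{proof}

For $M\in\GL_r(\cM)$, we define a $K$-linear map $\phi$ on rows $p\in\cM^r$ by
$\phi(p)=\sigma(p)M$. It satisfies $\phi(cp)=\sigma(c)\phi(p)$ for $c\in\cM$ and, as one sees on
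minors, it preserves linear independence over $\cM$.

\begin{lemma}
\label{lemma:structure}
Let $\pi\in\cM^r$ be non-zero. Suppose that there is a constant $C$ such that, for each $j\ge0$, we
can write $\phi^j\pi=\lambda_j\pi_j$ where $\lambda_j\in\cM^*$ and where $\pi_j\in\cR^r$ has its
weights in $[0,C]$. Then there exist an integer $e\ge1$, an element $a\in\cM^*$ and a monic
polynomial $S\in K[X]$ such that $S(a^{-1}\phi^e)\pi=0$.
\end{lemma}

\begin{proof}
Let $e\ge1$ be the least integer for which there is a relation
\[
 \phi^e\pi=a_0\pi+\cdots+a_{e-1}\phi^{e-1}\pi
\]
with coefficients in $\cM$, and put $a=a_0$. As $\phi\pi,\dots,\phi^e\pi$ are linearly independent,
we have $a\neq0$. Applying $\phi^j$ expresses $\pi_{j+e}$ in terms of the linearly independent
vectors $\pi_j,\dots,\pi_{j+e-1}$, the coefficient of $\pi_j$ being the inverse of
\[
 \eta_j=\frac{\lambda_{j+e}}{\sigma^j(a)\lambda_j}.
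\]
By Cramer's rule, the sequence $(\eta_j)_{j\ge0}$ is therefore bounded. Put $\psi=a^{-1}\phi^e$. For
all $i,j\ge0$, we find
\begin{equation}
\label{eq:psi}
 \phi^j\psi^i\pi=\lambda_j\,\eta_j\eta_{j+e}\cdots\eta_{j+(i-1)e}\,\pi_{j+ie}.
\end{equation}
Now let $s\ge1$ be the least integer for which there is a relation
$\psi^s\pi=\sum_{i<s}c_i\psi^i\pi$ with $c_i\in\cM$. Applying $\phi^j$ to it and using
\eqref{eq:psi}, we obtain
\[
 \pi_{j+se}=\sum_{i<s}\frac{\sigma^j(c_i)}{\eta_{j+ie}\cdots\eta_{j+(s-1)e}}\,\pi_{j+ie},
\]
where the vectors on the right are linearly independent. By Cramer's rule again, each sequence
$(\sigma^jc_i)_{j\ge0}$ is bounded, and so $c_i\in K$ by Lemma \ref{lemma:constant}.
\end{proof}

\begin{theorem}
\label{thm:zeros}
The set of zeros of a recurrent sequence is ultimately periodic.
\end{theorem}

\begin{proof}
Let $u$ be a recurrent sequence. We may assume that $u\neq0$ in $\cS$ and that its set of zeros $Z$
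is infinite, and we are free to replace $u$ by any of its shifts. The $\cM$-spaces spanned by
$\{\sigma^iu\,;\,i\ge j\}$ decrease with $j$, so we may assume that they are all equal to the same
space $V$. Let $x$ be a column whose $r$ entries form a basis of $V$. Then $\sigma x=Mx$ with
$M\in\GL_r(\cM)$, and $\sigma(px)=\phi(p)x$ for each $p\in\cM^r$.

It follows that $\phi$ maps $\Rel(Z-j)$ into $\Rel(Z-j-1)$. Thus the dimension of $\Rel(Z-j)$ is a
non-decreasing function of $j$ and, after shifting $u$ once more, we may assume that it has a
constant value $s\ge1$. Let $p_1,\dots,p_s$ be a basis of $\Rel(Z)$, and put
$\pi=p_1\wedge\cdots\wedge p_s$. As $\phi^jp_1,\dots,\phi^jp_s$ form a basis of $\Rel(Z-j)$, Lemma
\ref{lemma:relations} shows that their exterior product is proportional to a vector with weights in
$[0,sN]$. So Lemma \ref{lemma:structure} applies to $\pi$ and to the matrix $\bigwedge^sM$. Keeping
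the notation $\phi$ for the induced map, we get a relation $S(a^{-1}\phi^e)\pi=0$.

Since $M(y_k)$ is defined and invertible for each large $k$, the equation $\sigma x'=Mx'$ has $r$
solutions in $\cS^r$ whose values at each large $k$ form a basis of $K^r$. Choose $x_2,\dots,x_s$
among them, put $x_1=x$, and consider the $\cM$-linear map $L\colon\bigwedge^s\cM^r\to\cS$ given by
\[
 L(p'_1\wedge\cdots\wedge p'_s)=\det(p'_ix_j)_{1\le i,j\le s}.
\]
It satisfies $L\circ\phi=\sigma\circ L$, and so $S(a^{-1}\sigma^e)L(\pi)=0$. Choose a sequence $g$
with non-zero terms such that $\sigma^eg=ag$. Then $S(\sigma^e)(L(\pi)/g)=0$, which is a linear
recurrence with constant coefficients. By the Skolem--Mahler--Lech theorem \cite{Le}, the set of
zeros of $L(\pi)$ is ultimately periodic.

For large $k$, the linear map from $K^r$ to $K^s$ with rows $p_1(y_k),\dots,p_s(y_k)$ is surjective.
So it sends $x(k)$ to zero if and only if $L(\pi)$ vanishes at $k$ for each of the finitely many
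choices of $x_2,\dots,x_s$. Hence the set of common zeros of $p_1x,\dots,p_sx$ is ultimately
periodic. Up to a finite set, it contains $Z$ by definition of $\Rel(Z)$, and it is contained in $Z$
because $u$ is a linear combination of $p_1x,\dots,p_sx$ over $\cM$.
\end{proof}

\section{Growth}
\label{sec:growth}

Throughout this section, $V$ is a finite dimensional $\cM$-subspace of $\cS$ stable under $\sigma$,
and $\cA$ is the $\cM$-algebra that it generates. We denote by $\cA_e$ the $\cM$-span of the
products of at most $e$ elements of $V$. It is finite dimensional and stable under $\sigma$, so that
all elements of $\cA$ are recurrent.

\begin{lemma}
\label{lemma:domain}
There is a progression $I_0$ such that any element of $\cA$ with infinitely many zeros in $I_0$
vanishes at each large $k\in I_0$.
\end{lemma}

\begin{proof}
For a progression $I$, let $\mathfrak{a}(I)$ be the ideal of the elements of $\cA$ which vanish at
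each large $k\in I$. As $\cA$ is Noetherian, we can choose $I_0$ so that $\mathfrak{a}(I_0)$ is
maximal among these ideals. If $g\in\cA$ has infinitely many zeros in $I_0$, then, by Theorem
\ref{thm:zeros}, it vanishes on a progression $I\subseteq I_0$, and so
$g\in\mathfrak{a}(I)=\mathfrak{a}(I_0)$.
\end{proof}

We fix such a progression $I_0$, denote by $q_0$ its difference, and write $\cB$ and $\cB_e$ for the
images of $\cA$ and $\cA_e$ modulo $\mathfrak{a}(I_0)$. Then $\cB$ is a countable integral domain
containing $\cM$, and $\tau=\sigma^{q_0}$ induces an injective endomorphism of $\cB$ which preserves
each $\cB_e$. For non-zero $g\in\cB$ and large $k\in I_0$, we put
\[
 \nu_k(g)=-\rho^{-k}\log|g(k)|,
\]
so that
\begin{equation}
\label{eq:scaling}
 \nu_k(\tau g)=\rho^{q_0}\nu_{k+q_0}(g).
\end{equation}
By \eqref{eq:Liouville}, the numbers $\nu_k(g)$ are bounded for fixed $g$. A diagonal argument thus
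shows that each infinite subset of $I_0$ contains a sequence along which $\nu_k$ converges pointwise
on $\cB\setminus\{0\}$. Any such limit $\nu$, completed by $\nu(0)=\infty$, is a valuation on $\cB$.
We call it a \emph{limit valuation}. It agrees with $\kappa_0\ord$ on $\cM$ by \eqref{eq:ord}, and it
satisfies $|\nu(g)|\le\hh(g)$ for each $g\in\cA$ with non-zero image in $\cB$.

Choose elements $x_1,\dots,x_p$ of $\cA$ whose images form a transcendence basis of $\cB$ over
$\cM$, with possibly $p=0$, and put $x=(x_1,\dots,x_p)$. We view the polynomial ring $\cR[x]$ as a
subring of $\cB$. For $g\in\cR[x]$, the \emph{degree} of $g$ is its total degree in $x$, and
$\ord g$ is the least weight occurring in its coefficients. By Gauss' lemma, $\ord$ is a valuation on
$\cR[x]$.

\begin{lemma}
\label{lemma:Gauss}
For each $e\in\bN$, there is a constant $C_e$ such that
\[
 |\nu(g)-\kappa_0\ord g|\le C_e
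\]
for each limit valuation $\nu$ and each non-zero $g\in\cR[x]$ of degree $\le e$.
\end{lemma}

\begin{proof}
Put $H=\hh(x)$. For any $P\in\cR[x]$ of degree $\le E$, the ultrametric inequality gives
\begin{equation}
\label{eq:easy}
 \nu(P)\ge\kappa_0\ord P-EH.
\end{equation}
So we only need to bound $\nu(g)$ from above and, upon dividing $g$ by a monomial of $\cR$, we may
assume that $\ord g=0$. Write $m_E=\binom{E+p}{p}$. We choose successively integers $L$, $E\ge e$ and
$N\ge1$, independent of $g$ and $\nu$, such that
\[
 \kappa_0L\ge2\kappa,\quad L(m_E-m_{E-e})<m_E \et \kappa N>2EH.
\]
Then $m_EN+m_{E-e}LN>m_ELN$. So Lemma \ref{lemma:count} provides $P,\Lambda\in\cR[x]$, not both zero,
where $P$ has degree $\le E$ and weights in $[0,N)$, and $\Lambda$ has degree $\le E-e$ and weights
in $[0,LN)$, such that
\[
 \ord(P-\Lambda g)\ge LN.
\]
We have $P\neq0$, since otherwise the left hand side would be $\ord\Lambda<LN$. By Lemma
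\ref{lemma:height} and \eqref{eq:easy}, we get
\[
 \nu(P)\le\hh(P)\le\kappa N+EH<\kappa_0LN-EH\le\nu(P-\Lambda g).
\]
Therefore $\nu(\Lambda g)=\nu(P)$ and, as $\nu(\Lambda)\ge-EH$, we conclude that
$\nu(g)\le\kappa N+2EH$.
\end{proof}

Let $\Delta$ be the degree over $\cM(x)$ of the field of fractions of $\cB$. Given
$u_1,\dots,u_s\in\cB$ and indeterminates $Y=(Y_1,\dots,Y_s)$, we form the characteristic polynomial
of the multiplication by $\sum Y_ju_j$ in that extension and clear its denominators. This yields
$\Phi_0,\dots,\Phi_\Delta\in\cR[x,Y]$, with $\Phi_\Delta$ non-zero and independent of $Y$, such that
\begin{equation}
\label{eq:char}
 \sum_{i=0}^\Delta\Phi_i(x,Y)\,(Y_1u_1+\cdots+Y_su_s)^i=0 \quad\text{in }\cB[Y].
\end{equation}

\begin{lemma}
\label{lemma:finite}
There are only finitely many limit valuations, and they take pairwise distinct values at some
non-zero element of $\cB$.
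\end{lemma}

\begin{proof}
For non-zero $g\in\cB$, let $\Sigma(g)$ be the set of values $\nu(g)$ of the limit valuations at $g$.
This is also the set of limit points of the sequence $(\nu_k(g))_{k\in I_0}$. So, by
\eqref{eq:scaling}, we have $\Sigma(\tau g)=\rho^{q_0}\Sigma(g)$.

Fix $e$, form \eqref{eq:char} for a basis $u_1,\dots,u_s$ of $\cB_e$ over $\cM$, and let $e'$ bound
the degrees of the $\Phi_i$ in $x$. Let $g\in\cB_e$ be non-zero. Multiplying $g$ by a non-zero element
of $\cR$ only translates $\Sigma(g)$, so we may write $g=\sum P_ju_j$ with $P_j\in\cR$. Then
$\sum_i g_ig^i=0$, where the $g_i=\Phi_i(x,P)\in\cR[x]$ have degree $\le e'$ and $g_\Delta\neq0$. For
each limit valuation $\nu$, two non-zero terms of this sum have the same valuation. By Lemma
\ref{lemma:Gauss}, $\nu(g)$ is then within $2C_{e'}$ of one of the numbers
\[
 \kappa_0(\ord g_i-\ord g_j)/(j-i) \qquad (0\le i<j\le\Delta,\ g_ig_j\neq0).
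\]
Thus $\Sigma(g)$ is covered by $\Delta^2$ intervals of length $4C_{e'}$. This applies to all the
elements $\tau^jg$ of $\cB_e$, hence to all the sets $\rho^{jq_0}\Sigma(g)$. Therefore $\Sigma(g)$ has
at most $\Delta^2$ elements.

Given finitely many distinct limit valuations, choose for each pair of them an element of $\cB$ at
which they differ. A product of powers of these elements, whose vector of exponents avoids finitely
many hyperplanes, is an element $g$ at which they take pairwise distinct values. So their number is
at most $\Delta^2$, and the lemma follows.
\end{proof}

\begin{theorem}
\label{thm:growth}
There is a progression $I\subseteq I_0$ such that, for each non-zero $g\in\cB$, the sequence
$\rho^{-k}\log|g(k)|$ has a finite limit along $I$.
\end{theorem}

\begin{proof}
Let $g_0$ be an element as in Lemma \ref{lemma:finite}. For each large $k\in I_0$, let $\nu^{(k)}$ be
a limit valuation whose value at $g_0$ is closest to $\nu_k(g_0)$. If $\nu_k$ converges pointwise to
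$\nu$ along some sequence, then $\nu^{(k)}=\nu$ for all large $k$ in that sequence. As each infinite
subset of $I_0$ contains such a sequence, we deduce that
\[
 \nu_k(g)=\nu^{(k)}(g)+o(1) \quad (k\in I_0)
\]
for each non-zero $g\in\cB$. Applying this to $g_0$ and $\tau g_0$ and using \eqref{eq:scaling}, we get
\[
 \rho^{q_0}\nu^{(k+q_0)}(g_0)=\nu^{(k)}(\tau g_0)+o(1).
\]
As there are only finitely many limit valuations, the term $o(1)$ vanishes for large $k$, and so
$\nu^{(k+q_0)}$ is then determined by $\nu^{(k)}$. Thus the sequence $(\nu^{(k)})_{k\in I_0}$ is
ultimately periodic, and it is constant on some progression $I$.
\end{proof}

Theorem \ref{thm:rec} follows. Indeed, as $a_r(y_k)\neq0$ for large $k$, the terms of $u$ lie in a
number field, which we may take to be $K$, and $u$ is recurrent. It remains to apply Theorem
\ref{thm:growth} to $u,\sigma u,\dots,\sigma^{q-1}u$, where $V$ is the span of the shifts of $u$ and
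$q$ is the difference of $I$. We also need the following extension to analytic coefficients.

\begin{corollary}
\label{cor:analytic}
Let $u_1,\dots,u_s\in\cB$ and $G_1,\dots,G_s\in\cO$. Suppose that
\[
 \theta_k=u_1(k)G_1(y_k)+\cdots+u_s(k)G_s(y_k)
\]
is non-zero for each large $k\in I$. Then $\rho^{-k}\log|\theta_k|$ has a finite limit along $I$.
\end{corollary}

\begin{proof}
Let $\Psi$ be a non-zero polynomial of degree $e$ in $p$ variables with coefficients in $\cO$, and let
$\Psi(k)$ be its value at $z=y_k$ and $x=x(k)$. We claim that $\log|\Psi(k)|=O(\rho^k)$ for large
$k\in I$. Indeed, let $w$ be the least weight occurring in $\Psi$, and let $T>w$. Truncating the
coefficients gives $\Psi^{[T]}\in\cR[x]$ with $\ord\Psi^{[T]}=w$. By Lemma \ref{lemma:Gauss} and
\eqref{eq:ord}, we have
\begin{align*}
 \log|\Psi^{[T]}(k)|&\ge-(\kappa_0w+C_e+o(1))\rho^k,\\
 \log|\Psi(k)-\Psi^{[T]}(k)|&\le-(\kappa_0T-e\hh(x)+o(1))\rho^k.
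\end{align*}
For $T$ large enough, this proves the lower bound in the claim. The upper bound is clear.

Now form \eqref{eq:char} for $u_1,\dots,u_s$, and put $\Psi_i=\Phi_i(x,G_1,\dots,G_s)$. Then
$\sum_i\Psi_i(k)\theta_k^i=0$ for each large $k\in I$, and $\Psi_\Delta\neq0$. Let $j$ be the least
index with $\Psi_j\neq0$. As $\theta_k\neq0$, we obtain
\[
 |\Psi_j(k)|\le\sum_{i>j}|\Psi_i(k)|\,|\theta_k|^{i-j},
\]
and the claim shows that $\rho^{-k}\log|\theta_k|$ is bounded from below. In view of \eqref{eq:ord},
it follows that, for $T$ large enough, the element $g=\sum u_iG_i^{[T]}$ of $\cB$ satisfies
$g(k)/\theta_k\to1$ along $I$. We conclude by applying Theorem \ref{thm:growth} to $g$.
\end{proof}

\section{Construction of the auxiliary polynomials}
\label{sec:constr}

In this section, $f_1,\dots,f_t$ are functions as in Theorem \ref{thm:main}, with $t\ge1$, and $\xi$
is the column of their values at $\alpha$. We first express $\xi$ in terms of values at the points
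$y_k$.

\begin{lemma}
\label{lemma:represent}
There exist a column $F$ of convergent series in $K[[z]]$, a sequence $b\in\cS$ with non-zero terms
and a matrix $B$ over $\cS$ such that
\begin{equation}
\label{eq:represent}
 b(k)\,\xi=B(k)F(y_k)
\end{equation}
for each large $k$, and such that the $\cM$-span of $b$ and of the entries of $B$ is stable under
$\sigma$.
\end{lemma}

\begin{proof}
Putting together the systems satisfied by the $f_i$, we obtain a column $G$ of convergent series which
contains them and satisfies $a_0(z)G(z)=A_0(z)G(\Omega z)$ on a neighborhood $U$ of the origin, where
$a_0\in K[z]$ is non-zero and $A_0$ is a matrix over $K[z]$. Since $\kappa_0>0$, there is an open
polydisk $U'$ centered at the origin and containing $\alpha$, on which the $f_i$ converge and on which
$\Omega^kz$ tends uniformly to $0$. Choose $k_0$ so that $\Omega^kU'\subseteq U$ and $a_0(y_k)\neq0$
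for all $k\ge k_0$. By iteration and analytic continuation, we get identities
\[
 a_1(z)f_i(z)=\sum_jP_{i,j}(z)\,G_j(\Omega^{k_0}z) \quad (z\in U')
\]
where $a_1,P_{i,j}\in K[z]$ and $a_1\neq0$.

Put $\partial_j=z_j\partial/\partial z_j$, and choose $\mu\in\bN^n$ of least length $|\mu|$ such that
$\partial^\mu a_1(\alpha)\neq0$. Let $F$ be the column of all the series $\partial^{\mu'}G_j$ with
$|\mu'|\le|\mu|$. We apply $\partial^\mu$ to the above identities and evaluate at $\alpha$. Since
$\partial_j(G\circ\Omega)=\sum_i\omega_{i,j}(\partial_iG)\circ\Omega$, this gives $\xi=B_0F(y_{k_0})$
for a matrix $B_0$ over $K$. Differentiating the system satisfied by $G$, we also find that
$a(z)F(z)=A(z)F(\Omega z)$ on $U$, where $a=a_0^{|\mu|+1}$ and $A$ is a matrix over $K[z]$. It
suffices to define $b(k_0)=1$, $B(k_0)=B_0$ and, for $k\ge k_0$,
\[
 b(k+1)=a(y_k)b(k) \et B(k+1)=B(k)A(y_k). \qedhere
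\]
\end{proof}

\begin{proposition}
\label{prop:aux}
Suppose that $\xi_1,\dots,\xi_t$ are algebraically independent over $\bQ$. Then there are constants
$R>1$, $c_1>0$ and $D_0\ge1$ with the following property. For each integer $D\ge D_0$, there exist a
real number $\Theta>0$ and non-zero polynomials $Q_j\in K[X_1,\dots,X_t]$ of degree $\le D$, defined
for all large $j$, such that
\[
 h(Q_j)\le c_1D^{-t}\,\Theta R^j
 \et
 \lim_{j\to\infty}R^{-j}\log\frac{|Q_j(\xi)|}{\|Q_j\|}=-\Theta.
\]
\end{proposition}

\begin{proof}
We apply the results of Section \ref{sec:growth} to the space $V$ spanned by $b$ and the entries of
$B$. Let $I=k_1+q\bN$ be the progression given by Theorem \ref{thm:growth}, and put
\[
 R=\rho^q,\quad c_1=8\,t!\,\kappa/\kappa_0 \et D_0=\lceil 8\kappa/\kappa_0\rceil.
\]
Let $D\ge D_0$ and $M=\binom{D+t}{t}$, so that $M\ge D^t/t!$ and $\kappa_0M\ge8\kappa$.

As $\dim_\cM\cB_e$ is positive and bounded by a polynomial in $e$, there is an integer $e$ such that
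$\dim_\cM\cB_{e+D}\le2\dim_\cM\cB_e$. Choose families $u=(u_1,\dots,u_r)$ and $u'=(u'_1,\dots,u'_s)$
in $\cA$ whose images are bases of $\cB_e$ and $\cB_{e+D}$ respectively, so that $s\le2r$. For
$\mu\in\bN^t$ with $|\mu|\le D$, formula \eqref{eq:represent} expresses $b(k)^Du_i(k)\xi^\mu$ as a
polynomial in the entries of $F(y_k)$ whose coefficients are the values at $k$ of fixed elements of
$\cA_{e+D}$. After dividing $u'$ by a suitable element of $K[z]$, we may assume that the coordinates
of these finitely many elements in the basis $u'$ belong to $K[z]$. Then, for each large $k\in I$, we
have
\[
 b(k)^Du_i(k)\,\xi^\mu=\sum_{l=1}^su'_l(k)\,G_{l,i,\mu}(y_k)
\]
for some convergent series $G_{l,i,\mu}\in K[[z]]$.

Choose an integer $N$ with
\begin{equation}
\label{eq:N}
 \kappa N>\hh(u)+\hh(u')+D\hh(b).
\end{equation}
Since $rM\cdot3N>s\cdot MN$, Lemma \ref{lemma:count} applied to the truncations $G_{l,i,\mu}^{[MN]}$
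provides elements $P_{i,\mu}$ of $\cR$, not all zero and with weights in $[0,3N)$, such that
\[
 E_l=\sum_{i,\mu}P_{i,\mu}G_{l,i,\mu}
 \quad\text{satisfies}\quad \ord E_l\ge MN \quad (1\le l\le s).
\]
Put $g_\mu=\sum_iP_{i,\mu}u_i$ and $Q^{(k)}=\sum_\mu g_\mu(k)X^\mu$. The $g_\mu$ are not all zero in
$\cB$. So, for each large $k\in I$, the polynomial $Q^{(k)}$ is non-zero and, as the coordinates of
$\xi$ are algebraically independent over $K$, we have
\begin{equation}
\label{eq:value}
 0\neq b(k)^DQ^{(k)}(\xi)=\sum_{l=1}^su'_l(k)E_l(y_k).
\end{equation}
By Corollary \ref{cor:analytic}, together with Theorem \ref{thm:growth} applied to $b$ and to the
non-zero $g_\mu$, the limit
\[
 \Theta_0=-\lim_{k\in I}\rho^{-k}\log\big(|Q^{(k)}(\xi)|/\|Q^{(k)}\|\big)
\]
exists and is finite.

By Lemma \ref{lemma:height}, the family $g=(g_\mu)$ satisfies $\hh(g)\le3\kappa N+\hh(u)<4\kappa N$.
Moreover, \eqref{eq:Liouville} gives $\log\|Q^{(k)}\|\ge-h(1,g(k))$. Combining this with
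\eqref{eq:value}, \eqref{eq:ord} and \eqref{eq:N}, we find
\[
 \Theta_0\ge\kappa_0MN-\hh(u')-D\hh(b)-\hh(g)\ge(\kappa_0M-4\kappa)N\ge\kappa_0MN/2.
\]
Therefore $h(Q^{(k)})\le4\kappa N\rho^k\le c_1D^{-t}\Theta_0\rho^k$ for each large $k\in I$. The
conclusion holds with $Q_j=Q^{(k_1+qj)}$ and $\Theta=\rho^{k_1}\Theta_0$.
\end{proof}

\begin{remark}
A multiplicity estimate would bound $\Theta_0/N$ from above in terms of $D$. No such bound is needed
below. What matters is that the limit exists and that $R$ does not depend on $D$.
\end{remark}

\section{Proof of Theorem \ref{thm:main}}
\label{sec:proof}

For $t=0$, the theorem is a form of Liouville's inequality. So we assume that $t\ge1$ and that
$\xi_1,\dots,\xi_t$ are algebraically independent over $\bQ$, and we put $\xi=(\xi_1,\dots,\xi_t)$.

\subsection*{Step 1.} We first reduce to the case $m=t$. Let $s$ be the degree of
$\bQ(\xi_1,\dots,\xi_m)$ over $\bQ(\xi)$, and fix a basis of this extension. Choose a non-zero
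$a\in\bZ[\xi]$ such that the matrices of multiplication by $a\xi_1,\dots,a\xi_m$ have their entries in
$\bZ[\xi]$. If $P$ is as in the theorem, then the norm of $a^dP(\xi_1,\dots,\xi_m)$ to $\bQ(\xi)$ is
$P^*(\xi)$ for a non-zero polynomial $P^*\in\bZ[X_1,\dots,X_t]$ with
\[
 \deg P^*\ll d,\quad \|P^*\|\ll_d\|P\|^s \et
 |P^*(\xi)|\ll_d\|P\|^{s-1}|P(\xi_1,\dots,\xi_m)|.
\]
So the required estimate for $P$ follows from the one for $P^*$, and we may assume that $m=t$.

\subsection*{Step 2.} Let $R$, $c_1$ and $D_0$ be as in Proposition \ref{prop:aux}, and put
$\eta=\lceil4R\rceil$. Starting with $A_0=0$ and $\epsilon_0=1$, define
\[
 A_r=4\eta(1+A_{r-1}) \et
 \epsilon_r=\min\{\epsilon_{r-1}/\eta,\ 1/(c_1A_r)\} \quad (1\le r\le t).
\]
Fix an integer $D\ge D_0$, together with the corresponding number $\Theta$ and polynomials $Q_j$,
which we make homogeneous of degree $D$. From now on, the terms $O(1)$ may depend on all these data.
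We claim that, for $r=1,\dots,t$, each unmixed homogeneous ideal $J$ of $K[X_0,\dots,X_t]$ of dimension
$r-1$ and degree $\le\epsilon_rD^{t+1-r}$ satisfies
\begin{equation}
\label{eq:claim}
 \log|J(\xi)|\ge-A_rD^rh(J)-O(1).
\end{equation}

We argue by induction on $r$. By Proposition \ref{prop:elim} (i), it suffices to treat the case of a
prime ideal $J=\gp$. Put
\[
 U=-\log|\gp(\xi)|,\quad S=-\log\dist(\xi,\gp) \et W=\min\{S,U\}.
\]
As the coordinates of $\xi$ are algebraically independent, $S$ is finite, and so is $U$ by Proposition
\ref{prop:elim} (iii). We may assume that
\begin{equation}
\label{eq:U}
 U>A_rD^rh(\gp),
\end{equation}
and it remains to show that $U=O(1)$.

\subsection*{Step 3.} Suppose that $U$ is large. By \eqref{eq:U} and Proposition \ref{prop:elim} (iii),
we have $S\ge U/(2r\deg\gp)-O(1)$, so that $W$ is large as well. Let $j$ be the integer determined by
\[
 2\Theta R^j\le W<2\Theta R^{j+1}.
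\]
It is large too, and so
\[
 -\frac{3}{2}\Theta R^j\le\log\|Q_j\|_\xi\le-\frac{3}{4}\Theta R^j.
\]
If $Q_j$ belonged to $\gp$, it would vanish at a point at distance $e^{-S}$ from $(1,\xi)$, and the mean
value inequality would give $\log\|Q_j\|_\xi\le-S+O(1)\le-2\Theta R^j+O(1)$, against the above lower
bound. Thus the polynomial $Q=Q_j^\eta$ does not belong to $\gp$. It satisfies $\deg Q=\eta D$,
\[
 h(Q)\le\eta c_1D^{-t}U+O(1) \et
 \log\|Q\|_\xi\le-3\Theta R^{j+1}+O(1)\le-W.
\]

\subsection*{Step 4.} We apply Proposition \ref{prop:elim} (iv) to $\gp$ and $Q$. If
$\|Q\|_\xi\le e^{-S}$, then $\delta=e^{-U}$. Otherwise we have $W<S$, so that $W=U$ and
$\delta=\|Q\|_\xi\le e^{-U}$. In both cases, $\log\delta\le-U$. Using \eqref{eq:U} and the bound on
$\deg\gp$, we also find
\[
 H\le\frac{\eta D\,U}{A_rD^r}+\eta c_1D^{-t}U\,\epsilon_rD^{t+1-r}+O(1)
  \le\frac{2\eta}{A_r}D^{1-r}U+O(1).
\]
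If $r=1$, the proposition gives $U\le H+O(1)$. If $r\ge2$, it provides an ideal $J'$ of dimension $r-2$
and degree at most $\eta\epsilon_rD^{t+2-r}\le\epsilon_{r-1}D^{t+2-r}$ which, by the induction
hypothesis, satisfies
\[
 -A_{r-1}D^{r-1}H-O(1)\le\log|J'(\xi)|\le-U+H+O(1).
\]
In both cases, we conclude that
\[
 U\le(1+A_{r-1})D^{r-1}H+O(1)\le U/2+O(1).
\]
Thus $U=O(1)$, and \eqref{eq:claim} is proved.

\subsection*{Step 5.} Let $d\ge1$ and take $D=\max\{D_0,\lceil d/\epsilon_t\rceil\}$. Let
$P\in\bZ[X_1,\dots,X_t]$ be a non-constant polynomial of degree $\le d$. Its homogenization generates
an unmixed ideal of dimension $t-1$ and degree $\le\epsilon_tD$, and we have
$h(P)\le[K:\bQ]\log\|P\|$. By \eqref{eq:claim} with $r=t$ and Proposition \ref{prop:elim} (ii), we
obtain
\[
 \log|P(\xi)|\ge-A_t\,[K:\bQ]\,D^t\log\|P\|-O(1),
\]
where the term $O(1)$ depends on $d$ but not on $P$. Since $D\le(D_0+\lceil1/\epsilon_t\rceil)d$ and
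since $A_t$, $D_0$ and $\epsilon_t$ do not depend on $d$, this completes the proof.

\begin{thebibliography}{99}

\bibitem{AB1}
B.~Adamczewski and Y.~Bugeaud,
\textit{On the complexity of algebraic numbers I. Expansions in integer bases},
Ann.\ of Math.\ \textbf{165} (2007), 547--565.

\bibitem{AB2}
B.~Adamczewski and Y.~Bugeaud,
\textit{Nombres r\'eels de complexit\'e sous-lin\'eaire: mesures d'irrationalit\'e et de
transcendance}, J.\ reine angew.\ Math.\ \textbf{658} (2011), 65--98.

\bibitem{AC}
B.~Adamczewski and J.~Cassaigne,
\textit{Diophantine properties of real numbers generated by finite automata},
Compos.\ Math.\ \textbf{142} (2006), 1351--1372.

\bibitem{AF1}
B.~Adamczewski and C.~Faverjon,
\textit{Mahler's method in several variables and finite automata}, arXiv:2012.08283.

\bibitem{AF2}
B.~Adamczewski and C.~Faverjon,
\textit{Algebraic independence measures for values of $E$-functions and $M$-functions},
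preprint, 2025.

\bibitem{AF3}
B.~Adamczewski and C.~Faverjon,
\textit{A Liouville-type inequality for values of Mahler $M$-functions}, preprint, 2026.

\bibitem{Be}
P.-G.~Becker,
\textit{Effective measures for algebraic independence of the values of Mahler type functions},
Acta Arith.\ \textbf{58} (1991), 239--250.

\bibitem{Bu}
Y.~Bugeaud, \textit{Approximation by algebraic numbers},
Cambridge Tracts in Math.\ 160, Cambridge Univ.\ Press, 2004.

\bibitem{GX}
D.~Ghioca and J.~Xie,
\textit{The dynamical Mordell--Lang conjecture for skew-linear self-maps}, with an appendix by
M.~Wibmer, Int.\ Math.\ Res.\ Not.\ (2020), 7433--7453.

\bibitem{Le}
C.~Lech, \textit{A note on recurring series}, Ark.\ Mat.\ \textbf{2} (1953), 417--421.

\bibitem{Ma}
K.~Mahler,
\textit{Arithmetische Eigenschaften der L\"osungen einer Klasse von Funktionalgleichungen},
Math.\ Ann.\ \textbf{101} (1929), 342--366.

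\bibitem{Ne1}
Yu.~V.~Nesterenko,
\textit{On a measure of the algebraic independence of the values of certain functions},
Mat.\ Sb.\ \textbf{128} (1985), 545--568.

\bibitem{Ne2}
Yu.~V.~Nesterenko,
\textit{Algebraic independence for values of Ramanujan functions} (Chapter 3), in: Introduction to
algebraic independence theory, Eds: Yu.~V.~Nesterenko and P.~Philippon, Lecture Notes in Math.\ 1752,
Springer-Verlag, 2001.

\bibitem{Ni}
Ku.~Nishioka,
\textit{Algebraic independence measures of the values of Mahler functions},
J.\ reine angew.\ Math.\ \textbf{420} (1991), 203--214.

\bibitem{Wi}
M.~Wibmer,
\textit{Skolem--Mahler--Lech type theorems and Picard--Vessiot theory},
J.\ Eur.\ Math.\ Soc.\ \textbf{17} (2015), 523--533.

\end{thebibliography}
\end{document}
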